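\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\alg}{\rho_{\mathrm{alg}}}
\newcommand{\fin}{\rho_{\mathrm{fin}}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

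\title[The logarithmic congruence property]{The congruence property for characters of $C_2$-cofinite vertex operator algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the characters of any $\NN$-graded $C_2$-cofinite vertex operator algebra, rational or not, are finite sums of quasi-modular forms for a congruence subgroup. The representation of $SL_2(\ZZ)$ that they generate is a direct sum of tensor products of representations with congruence kernel and symmetric powers of $\CC^2$. This extends the congruence property of characters from rational to logarithmic conformal field theory. We deduce it from an unbounded denominators theorem for logarithmic vector-valued modular forms: a component with integer Fourier coefficients is a sum of congruence quasi-modular forms if and only if the representation it generates is completely reducible, if and only if all power series in its modular transforms are linear combinations of integral ones. As a second application, we obtain a criterion for the character of a quasi-lisse vertex operator algebra to be quasi-modular.
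\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The representation theory of a strongly rational vertex operator algebra is governed by two theorems. Its modules form a modular tensor category, and its characters, which span a representation of $SL_2(\ZZ)$ by Zhu's theorem \cite{Zh}, are modular functions for a congruence subgroup. The second statement is called the congruence property. Following work of Bantay \cite{Ba}, it was proved for semisimple modular tensor categories by Ng and Schauenburg \cite{NS} and for vertex operator algebras by Dong, Lin, and Ng \cite{DLN}. For characters it also follows from the unbounded denominators theorem of Calegari, Dimitrov, and Tang \cite{CDT}.

Logarithmic conformal field theory keeps the $C_2$-cofiniteness condition but gives up semisimplicity, and one would like to know what becomes of these two theorems; see \cite{CG}. The first survives. McRae \cite{Mc1} used Deligne tensor products to obtain non-semisimple modular tensor categories from symplectic fermions and other extensions of tensor products of triplet algebras. More recently, \cite{Mc2} established modularity of the module category for every simple self-contragredient $\NN$-graded $C_2$-cofinite vertex operator algebra.

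The second theorem fails as stated, already for the examples in \cite{Mc1}. The even symplectic fermion algebra $SF_d^+$ has character
\begin{equation}\label{eqn:SF}
\frac{1}{2}\left(\frac{\eta(2\tau)^{2d}}{\eta(\tau)^{2d}}+\eta(\tau)^{2d}\right),
\end{equation}
which is a sum of forms of weights $0$ and $d$ and has an infinite $SL_2(\ZZ)$-orbit. In general, Miyamoto \cite{Mi1} showed that characters transform into combinations of characters with coefficients that are polynomials in $\tau$. They are thus components of logarithmic vector-valued modular forms in the sense of Knopp and Mason \cite{KM}. Explicit formulas show that they are built from theta functions and their derivatives in known families \cite{Fl, FGST1, FGST2}. But to our knowledge, there has been no general result relating them to classical modular forms, since the results of \cite{NS, DLN, CDT} all require $\tau\mapsto\tau+1$ to act semisimply.

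In this paper, we prove that the behavior of \eqref{eqn:SF} is general, provided that we allow the Eisenstein series $E_2$. Modular and quasi-modular forms may have poles at the cusps, and $\ch_M(\tau)=\mathrm{Tr}_M\,q^{L(0)-c/24}$.

\begin{thm}\label{thm:intro_VOA}
Let $V$ be an $\NN$-graded $C_2$-cofinite vertex operator algebra with central charge $c$ and simple modules $M_1,\ldots,M_n$. Let $m$ be a common denominator of the numbers $h-\frac{c}{24}$, for $h$ a conformal weight of a $V$-module, and let $\ell$ be the largest size of a Jordan block of $L(0)$ on a $V$-module.
\begin{enumerate}
\item Each character is a sum $\ch_{M_i}=f_0+f_1+\cdots+f_{\ell-1}$, where $f_k$ is a quasi-modular form for $\Gamma(2m)$ of weight $k$ and depth at most $k$, with rational Fourier coefficients.
\item The representation of $SL_2(\ZZ)$ generated by the characters is isomorphic to
\[
\bigoplus_{k=0}^{\ell-1} A_k\otimes\Sym^k\CC^2,
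\]
where each $A_k$ is a representation of $SL_2(\ZZ/2m\ZZ)$. In particular, it is completely reducible.
\item For $\gamma\in SL_2(\ZZ)$, we have $\ch_{M_i}(\gamma\tau)=\sum_l p_{il}(\tau)\ch_{M_l}(\tau)$ for certain polynomials $p_{il}$ with coefficients in $\QQ(e^{\pi i/m})[\frac{1}{2\pi i}]$.
\end{enumerate}
\end{thm}

We do not assume that $V$ is simple or self-contragredient. When $\ell=1$, the theorem says that characters are congruence modular functions and that their $S$-matrix may be taken to be cyclotomic, as in the rational case.

Theorem \ref{thm:intro_VOA} is a consequence of a result in number theory. Let $\cL$ be the algebra of components of logarithmic vector-valued modular forms of weight $0$ with rational exponents (Definition \ref{def:L}). For $f\in\cL$, let $W(f)$ be the span of the functions $f(\gamma\tau)$, $\gamma\in SL_2(\ZZ)$. Each element of $W(f)$ is a polynomial in $\tau$ whose coefficients are Laurent series in a root of $q$; we call these its \emph{coefficient series}.

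\begin{thm}\label{thm:main}
Suppose $f\in\cL$ has an expansion in $\ZZ((q^{1/m}))$ for some $m$. Then the following are equivalent:
\begin{enumerate}
\item The $SL_2(\ZZ)$-module $W(f)$ is completely reducible.
\item The coefficient series of all elements of $W(f)$ are $\CC$-linear combinations of series with integer coefficients.
\item There is a finite sum decomposition $f=\sum_{k\geq0} f_k$, where $f_k$ is a quasi-modular form of weight $k$ and depth at most $k$ for a congruence subgroup.
\end{enumerate}
When these conditions hold, $W(f)\cong\bigoplus_k A_k\otimes\Sym^k\CC^2$, where each $A_k$ has congruence kernel.
\end{thm}

Calegari, Dimitrov, and Tang ask in \cite[Section 7.4]{CDT} whether every integral component of a logarithmic vector-valued modular form is quasi-modular. Theorem \ref{thm:main} answers this question for completely reducible, and in particular for irreducible, representations. It also applies to quasi-lisse vertex operator algebras, whose characters include the Schur indices of four-dimensional superconformal field theories \cite{AK, BR}; see Corollary \ref{cor:quasi_lisse}.

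The main point of the proof is that reduction modulo $p$ removes logarithms at a controlled cost. If $f$ has integer coefficients, then its $p$th derivative with respect to $j$ vanishes modulo $p$. When the differential equation of $f$ has logarithmic solutions, this gives a linear relation modulo $p$ among the first few derivatives of $f$, whose coefficients are polynomials in $j$ of degree $O(p)$. For $E_2$, such a relation comes from the congruence $E_2\equiv E_{p+1}/E_{p-1}$. We show in Proposition \ref{prop:determinant} that there is no room for a second family of relations: together with the first, it would make a certain non-zero integer determinant divisible by too many primes. Thus $E_2$ accounts for all the logarithms. In Section \ref{sec:monodromy} we turn this into an action of $SL_2(\CC)$ on $W(f)$, and after factoring out that action we can apply \cite{CDT}.

Several ideas here come from earlier work. The relation between $p$-curvature and local monodromy is due to Katz \cite{Ka}. Playing divisibility by many primes against an archimedean estimate goes back to work on recurrent sequences \cite{PZ} and on algebraicity criteria \cite{CC, An, Bo}. The passage between symmetric powers and scalar modular forms is that of Kuga and Shimura \cite{KS}.

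We note two limitations. Theorem \ref{thm:intro_VOA} concerns characters; we do not prove the analogous statement for trace functions with arbitrary insertions, or for abstract non-semisimple modular tensor categories. Also, we do not answer the question of \cite{CDT} for all representations; see Remark \ref{rem:ordinary}.

\section{Preliminaries}

In this section, we fix notation and collect the results on modular forms and differential equations that we will need.

\subsection{Quasi-modular forms}\label{subsec:quasi}

Let $\Gamma=SL_2(\ZZ)$ act on the upper half plane $\HH$, let $T=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$, and set $q=e^{2\pi i\tau}$. For $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$, write $J=c\tau+d$. We use the notation
\[
D=q\frac{d}{dq},\qquad u=Dj=-\frac{E_4^2E_6}{\Delta},\qquad \partial=\frac{d}{dj}=u^{-1}D,\qquad x=\frac{E_2}{u}.
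\]
The series $u$ is a unit of $\ZZ((q))$, and
\begin{equation}\label{eqn:transf}
u\circ\gamma=J^2u,\qquad E_2\circ\gamma=J^2E_2+\frac{6}{\pi i}\,cJ .
\end{equation}
Ramanujan's differential equations show that $\partial u\in u(\frac{x}{6}+\QQ(j))$, and that the $\QQ(j)$-span of $u$, $ux$, $ux^2$ is stable under $\partial$. For a prime $p\geq5$, the congruences $E_{p-1}\equiv1$ and $E_{p+1}\equiv E_2$ give
\begin{equation}\label{eqn:x_mod_p}
x\equiv\frac{E_{p+1}}{E_{p-1}u}\pmod p .
\end{equation}
The right side has weight $0$, so $x$ reduces modulo $p$ to a rational function of $j$ of degree $O(p)$.

A \emph{quasi-modular form} of weight $k$ and depth at most $d$ for $\Gamma(M)$ is a sum $\sum_{i=0}^dE_2^ih_i$. Here $h_i$ is a modular form of weight $k-2i$ for $\Gamma(M)$, holomorphic on $\HH$ and meromorphic at the cusps. We use three standard facts (see \cite{Sh, Za}). A finite sum of quasi-modular forms determines its components $h_i$ in each weight uniquely. The modular forms of a given weight for $\Gamma(M)$ are spanned by forms with integer Fourier coefficients. Finally, if such a form has rational coefficients, then its $\Gamma$-translates have coefficients in $\QQ(e^{2\pi i/M})$.

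\subsection{Logarithmic modular functions}

\begin{defn}\label{def:L}
Let $\cL$ be the set of holomorphic functions $f$ on $\HH$ such that $W(f)=\mathrm{span}\{f\circ\gamma\mid\gamma\in\Gamma\}$ is finite dimensional, and such that for some $m$, all elements of $W(f)$ have convergent expansions in $\CC((t))[\tau]$, where $t=q^{1/m}$.
\end{defn}

We identify functions with their expansions, and we always take $m$ divisible enough for the finitely many functions under discussion. The set $\cL$ is an algebra which contains $j$, $u$, $\tau u$, $\tau^2u$, and $E_2$. It is stable under $j(j-1728)\partial=-E_4E_6\Delta^{-1}D$. There is no loss in considering only weight $0$, since multiplication by $\eta^{-2k}$ takes components of weight $k$ to components of weight $0$. We write $\ord f$ for the least exponent of $q$ in the coefficient series of $f$.

For $f\in\cL$ non-zero, let $w$ be a column vector whose $r$ entries form a basis of $W(f)$. Define $\rho:\Gamma\rightarrow GL_r(\CC)$ by $w\circ\gamma=\rho(\gamma)w$, and let $Y=(w,\partial w,\ldots,\partial^{r-1}w)$ be the Wronskian matrix.

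\begin{lemma}\label{lem:ODE}
With this notation:
\begin{enumerate}
\item If $\widetilde w$ is a vector of meromorphic functions with expansions in $\CC((t))(\tau)$ and $\widetilde w\circ\gamma=\rho(\gamma)\widetilde w$ for all $\gamma$, then $Y^{-1}\widetilde w\in\CC(j)^r$. The space $W(f)$ is the solution space of a Fuchsian equation of order $r$ over $\CC(j)$, and the $\partial^lf$ span a space of dimension $r$ over $\CC(j)$.
\item If $f\in\QQ((t))$, then this equation is defined over $\QQ(j)$, and $W(f)$ has a basis in $\QQ((t))[\log t]$.
\item If $b\geq0$ and every element of $W(f)$ has order at least $-b$, then $\ord f\leq rb+r^2/12$.
\end{enumerate}
\end{lemma}
\begin{proof}
The entries of $Y^{-1}\widetilde w$ are $\Gamma$-invariant and meromorphic, including at the cusp, so they lie in $\CC(j)$. Taking $\widetilde w=\partial^rw$ gives the equation, which is Fuchsian because its solutions have moderate growth. Any linear equation for $f$ over $\CC(j)$ holds on all of $W(f)$, so it has order at least $r$. This proves (1).

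The first claim in (2) holds because $\QQ((t))$ and $\CC$ are linearly disjoint over $\QQ$. For the second, write solutions as elements of $\CC((t))[\log t]$ and apply $\QQ$-linear maps $\CC\rightarrow\QQ$ to their coefficients. The results are again solutions, and they span $W(f)$.

For (3), take a basis of $W(f)$ containing $f$. Its Wronskian with respect to $D$ is a non-zero modular form of weight $r(r-1)$ with a character of $\Gamma$, holomorphic on $\HH$. Its order is at least $\ord f-(r-1)b$, and at most $r(r-1)/12$ by the valence formula.
\end{proof}

We will use the unbounded denominators theorem in the following form.

\begin{thm}[{\cite[Section 7.3]{CDT}}]\label{thm:CDT}
Consider a holomorphic vector-valued modular form of even weight for $PSL_2(\ZZ)$, of moderate growth at the cusp, on which $T$ acts semisimply. Any component with an expansion in $\ZZ[[q]]$ is a modular form for a congruence subgroup.
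\end{thm}

The next statement is a routine consequence, which we derive in Appendix \ref{app:CDT}.

\begin{cor}\label{cor:CDT}
Suppose $h\in\cL$ satisfies $W(h)\subseteq\CC((t))$, and $h$ is a $\CC$-linear combination of elements of $\ZZ((t))$. Then $h$ is invariant under a congruence subgroup.
\end{cor}

\subsection{The differential Galois group}\label{subsec:Galois}

Fix a non-zero $f\in\cL$, with $w$ and $\rho$ as above. Let $\cK\subseteq\CC((t))(\tau)$ be the field generated over $\CC(j)$ by $\tau$, $u$, the entries of $w$, and their derivatives. It contains $x$, and it is the Picard--Vessiot field of the Fuchsian equations with solution spaces $W(f)$ and $W(u)$. We use \cite{PS} as a reference for differential Galois theory. Let
\[
G\subseteq GL_r(\CC)\times SL_2(\CC)
\]
be the Zariski closure of $\{(\rho(\gamma),\gamma)\mid\gamma\in\Gamma\}$. By Schlesinger's density theorem, the automorphisms of $\cK$ over $\CC(j)$ that commute with $\partial$ are exactly those induced by elements $(R,h)\in G$. These act by $w\mapsto Rw$ and $\tau\mapsto h\tau$, and they act on $u$ and $E_2$ by \eqref{eqn:transf} with $h$ in place of $\gamma$.

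The projection $\pi:G\rightarrow SL_2(\CC)$ is surjective. Let $B$ be the inverse image of the group of upper triangular matrices. By \eqref{eqn:transf}, $B$ is the stabilizer of $x$, and $x$ is transcendental over $\CC(j)$ because its orbit is infinite. The algebraic closure of $\CC(j)$ in $\cK$ is the fixed field $K_\CC$ of the identity component $G^0$; it is a finite extension contained in $\CC((t))$. Since $B\cap G^0$ is a parabolic subgroup of $G^0$, it is connected, and so it equals $B^0$. The Galois correspondence now gives
\begin{equation}\label{eqn:alg_closure}
\{\xi\in\cK\mid \xi\text{ is algebraic over }\CC(j,x)\}=\cK^{B^0}=K_\CC(x).
\end{equation}

Finally, $T^m$ acts unipotently on $W(f)$. So there is a nilpotent matrix $N$ such that
\begin{equation}\label{eqn:w0}
w=e^{\tau N}w_0,\qquad w_0\in\CC((t))^r .
\end{equation}
Let $X^+,X^0,X^-$ be the standard basis of $\mathfrak{sl}_2$, with $X^+$ upper triangular. Since $G$ contains the unipotent element $(e^{mN},e^{mX^+})$, its Lie algebra $\mathfrak g$ contains $(N,X^+)$.

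\section{Reduction modulo primes}\label{sec:primes}

In this section, we prove that integrality restricts the logarithms which the group $B$ can produce. We keep the notation of Section \ref{subsec:Galois}, and we fix a non-zero element
\[
g\in\cL\cap\cK\cap\ZZ((t)).
\]
Let $F$ be the field generated over $\QQ(j,x)$ by $g$ and its derivatives.

\subsection{A determinant estimate}

The $\QQ(j)$-span of the derivatives of $g$ is finite dimensional by Lemma \ref{lem:ODE}. It is spanned by finitely many $y_l\in\cL\cap\ZZ((t))$, namely by integer multiples of the functions $(j(j-1728)\partial)^lg$. Choose among them a transcendence basis $z_1,\ldots,z_s$ of $F$ over $\QQ(j,x)$.

For a set $S$ of primes, let $\vartheta_S(X)=\sum_{p\in S,\,p\leq X}\log p$. We say that $S$ has \emph{positive upper density} if $\limsup_{X\to\infty}\vartheta_S(X)/X>0$.

\begin{prop}\label{prop:determinant}
Let $S$ have positive upper density and let $b\in\ZZ_+$. Then it is impossible that for every $p\in S$ there is a non-zero polynomial relation
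\[
R_p(j,z_1,\ldots,z_s)=0\quad\text{in }\FF_p((t))
\]
with coefficients in $\FF_p$, of degree at most $bp$ in $j$ and at most $b$ in each $z_l$.
\end{prop}
\begin{proof}
Suppose such relations exist; then $s\geq1$. By \eqref{eqn:x_mod_p}, after discarding finitely many primes and enlarging $b$, we may also assume that $x\equiv a_p(j)/a'_p(j)$ modulo each $p\in S$, for polynomials $a_p$, $a'_p$ of degree at most $bp$.

Let $k>b$ be a large integer, and let $n$ be large compared with $k$. The positive constants $c_1,c_2,\ldots$ below depend on neither $k$ nor $n$. Consider the $\mu=nk^{s+1}$ functions
\begin{equation}\label{eqn:monomials}
j^a\,u^kx^i\,z_1^{\alpha_1}\cdots z_s^{\alpha_s},\qquad 0\leq a<n,\quad 0\leq i,\alpha_1,\ldots,\alpha_s<k .
\end{equation}
They belong to $\cL\cap\ZZ((t))$ because $u^kx^i=u^{k-i}E_2^i$. They are linearly independent because $j,x,z_1,\ldots,z_s$ are algebraically independent over $\QQ$. There is $e_k\in\NN$, independent of $n$, such that all $\Gamma$-translates of these functions have order at least $-n-e_k$. Multiplying \eqref{eqn:monomials} by $\Delta^nq^{e_k}$ gives series $\psi_1,\ldots,\psi_\mu\in\ZZ[[t]]$ which are holomorphic for $|t|<1$.

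\medskip
\noindent\emph{Step 1: A non-zero determinant.} Let $\varphi$ be a non-zero linear combination of the functions \eqref{eqn:monomials}. Then $\varphi$ lies in the $\CC(j)$-span of the products of $u^kx^i$, $i\leq2k$, with monomials of degree at most $sk$ in the $y_l$. This span is stable under $\partial$. Its dimension is at most $c_1k^{s+1}$, because $x$ and the $y_l$ generate a finitely generated $\QQ(j)$-algebra of transcendence degree $s+1$. Thus parts (1) and (3) of Lemma \ref{lem:ODE} give $\dim W(\varphi)\leq c_1k^{s+1}$ and
\[
\ord\varphi\leq c_1k^{s+1}(n+e_k)+c_1^2k^{2s+2}/12 .
\]
Hence for $n$ large, the orders in $t$ of the non-zero elements of $\mathrm{span}\{\psi_l\}$ are $\mu$ integers
\[
0\leq m_1<\cdots<m_\mu\leq c_2\mu .
\]
Let $\Theta$ be the determinant of the matrix whose $(i,l)$ entry is the coefficient of $t^{m_i}$ in $\psi_l$. It is a non-zero integer, since a basis of the span with orders $m_1,\ldots,m_\mu$ makes this matrix triangular.

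\medskip
\noindent\emph{Step 2: An upper bound.} On the circle $|t|=\varrho<1$, both $|E_4^3|$ and $|\Delta|$ are at most $c_3(1-\varrho)^{-12}$. Since $\Delta^nj^a=E_4^{3a}\Delta^{n-a}$, on this circle we have
\[
|\psi_l|\leq C_{k,\varrho}\,\big(c_3(1-\varrho)^{-12}\big)^n
\]
with $C_{k,\varrho}$ independent of $n$. Cauchy's estimate then yields
\[
\log|\Theta|\leq\mu\log(\mu\, C_{k,\varrho})+n\mu\log\big(c_3(1-\varrho)^{-12}\big)+c_2\mu^2\log(1/\varrho).
\]
Taking $\varrho=1-k^{-s-1}$, we obtain
\begin{equation}\label{eqn:upper}
\limsup_{n\to\infty}\frac{\log|\Theta|}{\mu^2}\leq c_4\,\frac{\log k}{k^{s+1}} .
\end{equation}

\medskip
\noindent\emph{Step 3: A lower bound.} Let $p\in S$ and set $H=n+bkp$. Reduce the functions \eqref{eqn:monomials} modulo $p$ and multiply them by $(a'_p(j)/u)^k$. They become polynomials in $j,z_1,\ldots,z_s$ of degree less than $H$ in $j$ and less than $k$ in each $z_l$. Such polynomials form a space of dimension $Hk^s$. The multiples of $R_p$ in this space vanish in $\FF_p((t))$, and they form a subspace of dimension at least $(H-bp)(k-b)^s$. So the reductions of the $\psi_l$ span a space of dimension at most
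\[
Hk^s-(H-bp)(k-b)^s\leq c_5(nk^{s-1}+pk^s).
\]
If $k^2\geq4c_5$ and $p\leq X:=nk/(4c_5)$, this is at most $\mu/2$. In that case the matrix defining $\Theta$ has rank at most $\mu/2$ modulo $p$, and hence $p^{\lceil\mu/2\rceil}$ divides $\Theta$.

By the density assumption, there is $\delta>0$, independent of $k$, such that $\vartheta_S(X)\geq\delta X$ for infinitely many $n$. For these $n$,
\[
\frac{\log|\Theta|}{\mu^2}\geq\frac{\delta X}{2\mu}=\frac{\delta}{8c_5k^s}.
\]
This contradicts \eqref{eqn:upper} when $k$ is large.
\end{proof}

\subsection{Linear disjointness}

An ultraproduct lets us treat all large primes at once. The sets of primes whose complements do not have positive upper density form a proper filter. Fix an ultrafilter $\cU$ containing it, so that every member of $\cU$ has positive upper density. Let $\Omega$ be the ultraproduct of the fields $\FF_p((t))$ with respect to $\cU$. Reduction modulo $p$ embeds the field
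\[
\cR=\bigcup_{M\geq1}\ZZ[1/M]((t))
\]
in $\Omega$, and $F\subseteq\cR$. Let $\Omega_0\subseteq\Omega$ be the subfield of elements represented by sequences of rational functions of $j$ of degree $O(p)$. It contains $\QQ(j,x)$ by \eqref{eqn:x_mod_p}. Proposition \ref{prop:determinant} says that $z_1,\ldots,z_s$ are algebraically independent over $\Omega_0$. We need a slightly stronger statement.

\begin{prop}\label{prop:disjoint}
The fields $F$ and $\Omega_0$ are linearly disjoint over $\QQ(j,x)$.
\end{prop}
\begin{proof}
Let $K=K_\CC\cap\QQ((t))$. Since $\QQ((t))$ and $\CC$ are linearly disjoint over $\QQ$, the field $K$ is a finite extension of $\QQ(j)$. Eisenstein's theorem on algebraic power series shows that $K\subseteq\cR$. The minimal polynomial in $\ZZ[j][Z]$ of a primitive element of $K$ is absolutely irreducible, because $\QQ$ is algebraically closed in $\QQ((t))$. By the Bertini--Noether theorem, it remains irreducible over $\FF_p(j)$ for all large $p$, and hence it is irreducible over $\Omega_0$. Thus $[K\Omega_0:\Omega_0]=[K:\QQ(j)]$, and it follows that $K(x)$ and $\Omega_0$ are linearly disjoint over $\QQ(j,x)$.

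Next we show that $K(x)$ is algebraically closed in $KF$. If $\xi\in KF$ is algebraic over $K(x)$, then \eqref{eqn:alg_closure} expresses $\xi$ as a rational function of $x$ with coefficients in $K_\CC$. Write this function in lowest terms with monic denominator. The group $\Aut(\CC)$ acts on $\CC((t))$ through coefficients. It fixes $\xi$, $j$, and $x$, and it preserves the field of series that are algebraic over $\CC(j)$. As $x$ is transcendental over that field, $\Aut(\CC)$ fixes the coefficients of our rational function. So they lie in $K$, as required.

Thus $KF$ is a regular extension of $K(x)$. By Proposition \ref{prop:determinant}, it is free from $K\Omega_0$ over $K(x)$. A regular extension is linearly disjoint from any extension from which it is free \cite[Chapter VIII, Section 4]{La}, so $KF$ and $K\Omega_0$ are linearly disjoint over $K(x)$. The proposition now follows from the first paragraph and transitivity of linear disjointness.
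\end{proof}

\subsection{Absence of logarithms}

We can now prove the main result of this section.

\begin{thm}\label{thm:no_logs}
Let $g\in\cL\cap\cK\cap\ZZ((t))$, and let $\beta$ be an automorphism of $\cK$ induced by an element of $B$. Then $\beta(g)\in\CC((t))$, that is, $\tau$ does not occur in the expansion of $\beta(g)$.
\end{thm}
\begin{proof}
Let $y=(g,\partial g,\ldots)$ be a row vector of derivatives forming a basis of their $\QQ(j)$-span. Let $z$ be a subvector of $y$, containing $g$, which is a basis of their $\QQ(j,x)$-span. Then
\[
\partial y=yC,\qquad\partial z=zA,\qquad y=zP,\qquad PC=AP+\partial P,
\]
where $C$ has entries in $\QQ(j)$, the matrices $A$ and $P$ have entries in $\QQ(j,x)$, and $P$ contains an identity submatrix of the size of $A$.

\medskip
\noindent\emph{Step 1: The $p$-curvature of $A$ vanishes for infinitely many $p$.} Set $C_0=1$ and $C_{l+1}=\partial C_l+CC_l$, so that $\partial^ly=yC_l$. Define $A_l$ in the same way. The recursion shows that the entries of $C_l$ have degree $O(l)$ in $j$, and that their reductions are defined outside a finite set of primes independent of $l$. So the reductions of the $C_p$ modulo $p$ define a matrix $C_\infty$ over $\Omega_0$.

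For $p\nmid m$, the operator $\partial^p$ is a continuous derivation of $\FF_p((t))$. It kills $j$, and $dj/dt\neq0$, so $\partial^p=0$. Therefore $yC_p\equiv0$ modulo $p$, which means that $zPC_\infty=0$ in $\Omega$. The entries of $z$ are linearly independent over $\Omega_0$ by Proposition \ref{prop:disjoint}, so $PC_\infty=0$. On the other hand, induction on $l$ gives
\[
PC_l=\sum_{i=0}^l\binom{l}{i}A_{l-i}\,\partial^iP,
\]
so that $PC_p\equiv A_pP$ modulo $p$. We conclude that $A_p\equiv0$ modulo $p$ for all $p$ in a member of $\cU$. The matrix $A_p$ is the $p$-curvature of the system $\partial z=zA$. Its vanishing depends neither on the basis nor on the derivation used to compute it \cite[Section 5]{Ka}.

\medskip
\noindent\emph{Step 2: The system has no logarithmic solutions.} If $z'$ is any solution of $\partial z'=z'A$, then $z'P$ solves the system with matrix $C$, and $z'$ is a subvector of $z'P$. So by Lemma \ref{lem:ODE}, the system with matrix $A$ has a fundamental matrix over $\CC((t))[\log t]$. Since $A$ has entries in $\QQ((t))$, we may take it to be $e^{N_0\log t}Z_0$, where $N_0$ is a rational nilpotent matrix and $Z_0$ is invertible over $\QQ((t))$.

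Change basis using a sufficiently long truncation of $Z_0$. In the new basis, the matrix of the system with respect to $\theta=t\frac{d}{dt}$ has entries in $\cR$ and is equal to $N_0+O(t)$. For large $p$ we can reduce this change of basis modulo $p$. As $\theta^p=\theta$ on $\FF_p((t))$, the $p$-curvature with respect to $\theta$ is
\[
N_0^p-N_0+O(t)=-N_0+O(t).
\]
By Step 1, $N_0$ vanishes modulo infinitely many primes, so $N_0=0$.

Finally, $\beta$ fixes $j$ and $x$ and commutes with $\partial$, so $\beta(z)$ is a solution of the same system. Hence it is a constant linear combination of the rows of $Z_0$, and in particular $\beta(g)\in\CC((t))$.
\end{proof}

\section{Monodromy and quasi-modularity}\label{sec:monodromy}

In this section, we prove Theorem \ref{thm:main}. Let $f\in\cL\cap\ZZ((t))$ be non-zero. By Lemma \ref{lem:ODE}(2), we may choose $w$ with entries in $\QQ((t))[\log t]$, so that the vector $w_0$ in \eqref{eqn:w0} has entries in $\QQ((t))$. Write $f=\lambda w$ for a constant row vector $\lambda$. The vectors $\lambda\rho(\gamma)$ span all row vectors, and $\lambda N=0$ because $\tau$ does not occur in $f$.

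\subsection{An action of \texorpdfstring{$SL_2(\CC)$}{SL(2,C)}}

\begin{prop}\label{prop:sl2}
Assume condition (1) or condition (2) of Theorem \ref{thm:main}. Then there is a Lie algebra homomorphism $\sigma:\mathfrak{sl}_2\rightarrow\mathfrak{gl}_r$ such that $\sigma(X^+)=N$ and
\begin{equation}\label{eqn:equivariant}
\rho(\gamma)\sigma(X)\rho(\gamma)^{-1}=\sigma(\gamma X\gamma^{-1})
\end{equation}
for all $\gamma\in\Gamma$ and $X\in\mathfrak{sl}_2$.
\end{prop}
\begin{proof}
Let $\mathfrak k\subseteq\mathrm{Lie}\,B$ be the kernel of $\pi:\mathfrak g\rightarrow\mathfrak{sl}_2$, regarded as a subalgebra of $\mathfrak{gl}_r$. Let $\mathfrak c$ be its centralizer in $\mathfrak g$, which is an ideal stable under $G$. We will see in both cases that $\pi(\mathfrak c)=\mathfrak{sl}_2$. Granting this, $\mathfrak c$ is a central extension of $\mathfrak{sl}_2$, so $\pi$ maps $[\mathfrak c,\mathfrak c]$ isomorphically onto $\mathfrak{sl}_2$. The inverse isomorphism has the form $X\mapsto(\sigma(X),X)$. Then $\sigma$ satisfies \eqref{eqn:equivariant} and its image commutes with $\mathfrak k$. It will remain to show that the element
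\[
N_1=N-\sigma(X^+)\in\mathfrak k
\]
is zero.

First assume (2). The entries of $w_0$ are rational series which are linear combinations of integral ones, so they have bounded denominators. They are also $\CC[\tau]$-linear combinations of entries of $w$, so $u^ew_0$ has entries in $\cL\cap\cK$ for $e$ large. Take $(R,h)\in B$, where $h$ has diagonal entries $\alpha$ and $\alpha^{-1}$. The corresponding automorphism sends $\tau$ to $\alpha^2\tau+\alpha'$ for some $\alpha'\in\CC$, and it sends $u^ew_0=u^ee^{-\tau N}w$ to
\[
\alpha^{-2e}u^e\,e^{-(\alpha^2\tau+\alpha')N}R\,e^{\tau N}w_0 .
\]
By Theorem \ref{thm:no_logs}, $\tau$ does not occur in this vector. Differentiating with respect to the formal variable $\tau$ gives $(RN-\alpha^2NR)w=0$, and so
\begin{equation}\label{eqn:scaling}
RNR^{-1}=\alpha^2N\qquad\text{for all }(R,h)\in B.
\end{equation}
In particular $\mathfrak k$ commutes with $N$, so $(N,X^+)\in\mathfrak c$. Thus $\pi(\mathfrak c)$ is a non-zero ideal of $\mathfrak{sl}_2$, and it is all of $\mathfrak{sl}_2$. Since $(\sigma(X^0),X^0)\in\mathrm{Lie}\,B$, equation \eqref{eqn:scaling} yields $[\sigma(X^0),N]=2N$. But $N_1$ commutes with $\sigma(X^0)$, so also $[\sigma(X^0),N]=2\sigma(X^+)$. Hence $N_1=0$.

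Now assume (1). Then $G$ has a faithful completely reducible representation, so it is reductive. Thus $\mathfrak k$ has a complementary ideal in $\mathfrak g$, and $\pi(\mathfrak c)=\mathfrak{sl}_2$. The matrix $N_1$ is nilpotent, since $N$ and $\sigma(X^+)$ are commuting nilpotent matrices. Let $U$ be the span of the row vectors $\lambda R$ for $(R,h)\in B$; it is stable under $\mathfrak k$. Theorem \ref{thm:no_logs} applied to $f$ says that $\tau$ does not occur in $\lambda Rw$. That is, $UN=0$.

So $N_1$ acts on $U$ as $-\sigma(X^+)$, which commutes with $\mathfrak k$. Now $U$ is a completely reducible $\mathfrak k$-module because $\ker\pi$ is reductive. The element $N_1\in\mathfrak k$ preserves each simple summand and acts on it by a scalar, which must be $0$. Therefore $UN_1=0$. The group $G$ is the product of $B$ and the subgroup with Lie algebra $[\mathfrak c,\mathfrak c]$, and this subgroup commutes with $N_1$. So $\lambda RN_1=0$ for all $(R,h)\in G$, which gives $N_1=0$.
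\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{subsec:proof}

Assume (1) or (2), and let $\alg:SL_2(\CC)\rightarrow GL_r(\CC)$ be the representation with differential $\sigma$. By \eqref{eqn:equivariant}, the formula
\[
\fin(\gamma)=\alg(\gamma)^{-1}\rho(\gamma)
\]
defines a representation of $\Gamma$ which commutes with $\alg$. Since $\sigma(X^+)=N$, we have $\fin(T^m)=1$. Decomposing $\CC^r$ under $\alg$ shows that $W(f)\cong\bigoplus_kA_k\otimes\Sym^k\CC^2$, where the $A_k$ are trivial on $\ker\fin$. We must prove (3) and show that $\ker\fin$ is a congruence subgroup.

Set $\varepsilon=\frac{\pi i}{6}E_2$ and $g_\tau=e^{\tau X^+}e^{\varepsilon(\tau)X^-}\in SL_2(\CC)$. A matrix calculation using \eqref{eqn:transf} gives
\[
\gamma g_\tau=g_{\gamma\tau}\,\mathrm{diag}(J^{-1},J).
\]
So the vector $v=\alg(g_\tau)^{-1}w=e^{-\varepsilon\sigma(X^-)}w_0$ is holomorphic on $\HH$, has entries in $\CC((t))$, and satisfies
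\begin{equation}\label{eqn:v}
v\circ\gamma=\alg(\mathrm{diag}(J^{-1},J))\,\fin(\gamma)\,v .
\end{equation}
For $0\leq i\leq k$, let $v_{k,i}$ be the component of $v$ which lies in the $\Sym^k\CC^2$-isotypic subspace and has $\sigma(X^0)$-eigenvalue $2i-k$. Then $v_{k,i}\circ\gamma=J^{k-2i}\fin(\gamma)v_{k,i}$. Since $\lambda\sigma(X^+)=0$, the functional $\lambda$ vanishes on all but the lowest weight space of each isotypic subspace. Thus
\begin{equation}\label{eqn:f_expansion}
f=\lambda e^{\varepsilon\sigma(X^-)}v=\sum_k\sum_{i=0}^k\frac{\varepsilon^i}{i!}\,h_{k,i},\qquad h_{k,i}=\lambda\,\sigma(X^-)^iv_{k,i}.
\end{equation}
Each $h_{k,i}$ is a component of a vector-valued modular form of weight $k-2i$ without logarithms.

To apply Corollary \ref{cor:CDT}, we express $h_{k,i}$ in terms of $f$. The vector $\widetilde v=u^i\sigma(X^-)^iv_{k,i}$ lies in a lowest weight space, of weight $-k$, and it satisfies \eqref{eqn:v}. Hence $\widetilde w=\alg(g_\tau)\widetilde v$ satisfies $\widetilde w\circ\gamma=\rho(\gamma)\widetilde w$. By Lemma \ref{lem:ODE}(1), $\widetilde w\in Y\CC(j)^r$. Applying $\lambda$, we get
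\[
u^ih_{k,i}=\lambda\widetilde w\in\sum_{l<r}\CC(j)\,\partial^lf .
\]
Each $\partial^lf$ has bounded denominators. So for a suitable non-zero polynomial $a$, the function $\eta^{-2k}a(j)u^ih_{k,i}$ satisfies the hypotheses of Corollary \ref{cor:CDT}, with $m$ replaced by $12m$. It follows that all the $h_{k,i}$ are modular forms for some $\Gamma(M)$. Now \eqref{eqn:f_expansion} proves (3).

For $\gamma\in\Gamma(M)$, replacing $\lambda$ with $\lambda\fin(\gamma)$ leaves every $h_{k,i}$ unchanged. By \eqref{eqn:f_expansion}, this means $\lambda\fin(\gamma)=\lambda$. The row vectors fixed by $\fin(\Gamma(M))$ form a subspace which is stable under $\fin$ and $\alg$, hence under $\rho$. Since it contains $\lambda$, it contains all row vectors, so $\Gamma(M)\subseteq\ker\fin$.

Conversely, assume (3), and write $f_k=\sum_{i\leq k}E_2^ih_i$ with each $h_i$ modular for $\Gamma(M)$. By \eqref{eqn:transf},
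\begin{equation}\label{eqn:fk}
f_k\circ\gamma=\sum_{i=0}^kJ^{k-i}\Big(JE_2+\frac{6c}{\pi i}\Big)^i\,(h_i|_{k-2i}\gamma).
\end{equation}
This proves (2). For $\gamma\in\Gamma(M)$, the right side is a homogeneous polynomial of degree $k$ in $(c,d)$, so $f_k$ generates a quotient of $\Sym^k\CC^2$ under $\Gamma(M)$. Thus $W(f)$ is contained in a sum of simple modules for the normal subgroup $\Gamma(M)$, which has finite index. This proves (1). \qed

\begin{remark}\label{rem:level}
If $W(f)\subseteq\CC((q^{1/m}))[\tau]$, then we may take $M=2m$. Indeed, $\ker\fin$ is a normal congruence subgroup containing $T^m$, so it contains $\Gamma(2m)$ by Wohlfahrt's theorem, in the form given in \cite{KSV}. Moreover, the forms $h_i$ in (3) have rational coefficients. This is because $\Aut(\CC)$ preserves the spaces of modular forms for $\Gamma(2m)$, and $f$ determines the $h_i$ uniquely.
\end{remark}

\begin{remark}\label{rem:ordinary}
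We do not know whether the conditions of Theorem \ref{thm:main} always hold, and there is a reason to expect this to be difficult. Suppose $\sum a_nq^n$ is a newform of weight at least $3$ with integer coefficients, such that $p\mid a_p$ for every prime $p$. Then $\sum(a_n/n)q^n$ is an element of $\cL$ with integer coefficients, and it is not quasi-modular. So an unconditional statement would imply that every such newform has an ordinary prime.
\end{remark}

\section{Characters of vertex operator algebras}

In this section, we apply Theorem \ref{thm:main} to vertex operator algebras. By a module we mean a grading-restricted generalized module.

\subsection{\texorpdfstring{$C_2$}{C2}-cofinite algebras}

Let $V$ be $\NN$-graded and $C_2$-cofinite. Its modules form a finite abelian category \cite{Hu}, so there is a projective generator $P$. By \cite[Section 5]{Mi1}, the central charge and all conformal weights are rational, and $\Gamma$ acts on the finite-dimensional space of torus one-point functions. This space contains the trace functions of modules, and it is spanned by pseudo-trace functions. By \cite{GZ}, it suffices to use the pseudo-traces on $P$ associated to symmetric linear functionals on $\mathcal E=\mathrm{End}_V(P)^{\mathrm{op}}$.

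The following consequence is due to Miyamoto \cite{Mi1}. We recall the argument because it supplies exactly the integrality that we need.

\begin{prop}\label{prop:Miyamoto}
With notation as in Theorem \ref{thm:intro_VOA}, each $\ch_{M_i}(\gamma\tau)$ is a linear combination of the functions $\tau^a\ch_{M_l}(\tau)$ with $0\leq a<\ell$.
\end{prop}
\begin{proof}
Evaluating one-point functions at the vacuum, we see that $\ch_{M_i}(\gamma\tau)$ is the pseudo-trace of $q^{L(0)-c/24}$ on $P$ for some symmetric linear functional $\phi$ on $\mathcal E$. Each generalized weight space $P_{[h]}$ is a projective right $\mathcal E$-module. If $e_l$ is a primitive idempotent corresponding to $M_l$, then $e_l\mathcal E$ occurs in $P_{[h]}$ with multiplicity $\dim(M_l)_{[h]}$. The nilpotent part $L^{nil}(0)$ of $L(0)$ is central in $\mathcal E$. So the pseudo-trace is
\[
\sum_l\phi\big(e_l\,e^{2\pi i\tau L^{nil}(0)}\big)\ch_{M_l}(\tau),
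\]
and the coefficients are polynomials in $\tau$ of degree less than $\ell$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:intro_VOA}]
Characters lie in $\ZZ((q^{1/m}))$. By Proposition \ref{prop:Miyamoto}, they belong to $\cL$ and satisfy condition (2) of Theorem \ref{thm:main}. The proposition also gives $N^\ell=0$, so $\Sym^k\CC^2$ can occur in $W(\ch_{M_i})$ only for $k<\ell$. Part (1) now follows from \eqref{eqn:f_expansion} and Remark \ref{rem:level}.

The representation in part (2) is a quotient of $\bigoplus_iW(\ch_{M_i})$. This is a direct sum of modules $A\otimes\Sym^k\CC^2$ with $A$ a simple $SL_2(\ZZ/2m\ZZ)$-module, and these modules are simple because $\Gamma(2m)$ is Zariski dense in $SL_2(\CC)$. Part (2) follows.

For part (3), equation \eqref{eqn:fk} and Section \ref{subsec:quasi} show that the coefficient series of $\ch_{M_i}(\gamma\tau)$ have coefficients in the ring $\QQ(e^{\pi i/m})[\frac{1}{2\pi i}]$. They are also linear combinations of characters, which are rational series. So they are linear combinations of characters over that ring.
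\end{proof}

The same conclusion holds for graded traces of automorphisms.

\begin{cor}
Let $V$ be simple, $C_2$-cofinite, and of CFT type, and let $g$ be an automorphism of $V$ of finite order. Then $\mathrm{Tr}_V\,g\,q^{L(0)-c/24}$ is a finite sum of quasi-modular forms for a congruence subgroup.
\end{cor}
\begin{proof}
The fixed-point subalgebra $V^{\langle g\rangle}$ is $C_2$-cofinite by \cite{Mi2}. The graded trace is a linear combination of the characters of the eigenspaces of $g$, and these are $V^{\langle g\rangle}$-modules.
\end{proof}

Both features that distinguish Theorem \ref{thm:intro_VOA} from the rational case do occur. By \eqref{eqn:SF}, the representation for $SF_d^+$ involves $\Sym^d\CC^2$. Thus there is no absolute bound on the weights $k$, even though these algebras have only four simple modules \cite[Section 5]{Mc1}. Forms of positive depth appear in the characters of the triplet algebras $\mathcal W_{p,q}$, which involve second derivatives of theta functions \cite{FGST2}.

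\subsection{Quasi-lisse algebras}

The character of a quasi-lisse vertex operator algebra satisfies a monic modular linear differential equation of weight $0$ \cite{AK}. Hence its $\Gamma$-translates span a finite-dimensional space of holomorphic functions. We do not have an analogue of Proposition \ref{prop:Miyamoto} here, but condition (1) of Theorem \ref{thm:main} gives the following criterion.

\begin{cor}\label{cor:quasi_lisse}
Let $V$ be a quasi-lisse vertex operator algebra of CFT type with rational central charge. Then $\ch_V$ has the form in Theorem \ref{thm:main}(3) if and only if its $\Gamma$-translates span a completely reducible representation. In particular, this holds if $\ch_V$ satisfies a modular linear differential equation with irreducible monodromy.
\end{cor}
\begin{proof}
It is enough to show that $\ch_V\in\cL$. Its minimal equation over $\CC(j)$ is Fuchsian by \cite{AK}, so we only need the exponents at the cusp to be rational. We have $q\in j^{-1}(1+j^{-1}\ZZ[[j^{-1}]])$, and $c$ is rational. So $j^{-c/24}\ch_V$ is a convergent power series in $j^{-1}$ with rational coefficients, whose common denominators grow at most geometrically. It is therefore a $G$-function. By the theorems of Chudnovsky and Katz (see \cite{An}), the minimal equation of a $G$-function has rational exponents at every singularity.
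\end{proof}

\appendix

\section{Proof of Corollary \ref{cor:CDT}}\label{app:CDT}

Let $\cL_0$ be the vector space of all $h\in\cL$ with $W(h)\subseteq\CC((t))$. We first show that $\cL_0$ is stable under the action of $\Aut(\CC)$ on Fourier coefficients.

Let $h\in\cL_0$, and consider its equation over $\CC(j)$ from Lemma \ref{lem:ODE}. At each $j_0\in\CC$, this equation has a basis of solutions which are power series in $(j-j_0)^{1/e}$, where $e=3$ for $j_0=0$, $e=2$ for $j_0=1728$, and $e=1$ otherwise. At infinity it has a basis of solutions in $\CC((j^{-1/m}))$. These properties of formal solutions are preserved by any $\varphi\in\Aut(\CC)$. They imply that all singularities are regular, so the formal solutions converge. Thus the solutions of the conjugate equation extend to holomorphic functions on $\HH$, and they form a $\Gamma$-stable subspace of $\CC((t))$. The series $h^\varphi$ is one of them, so $h^\varphi\in\cL_0$.

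Now let $h$ be as in Corollary \ref{cor:CDT}. Write $h=\sum_{a=1}^nc_ag_a$, where $g_a\in\ZZ((t))$ and the $c_a\in\CC$ are linearly independent over $\QQ$. The vectors $(\varphi(c_1),\ldots,\varphi(c_n))$ for $\varphi\in\Aut(\CC)$ span $\CC^n$, since their annihilator is stable under $\Aut(\CC)$ and is therefore defined over $\QQ$. So each $g_a$ is a linear combination of conjugates of $h$, and $g_a\in\cL_0$.

The function $g_a(m\tau)$ has an expansion in $\ZZ((q))$. Its $\Gamma$-translates are obtained from elements of $W(g_a)$ by the finitely many substitutions $\tau\mapsto(a'\tau+b')/d'$ with $a'd'=m$ and $0\leq b'<d'$. So they span a finite-dimensional space on which $T$ has finite order. For $e$ large, Theorem \ref{thm:CDT} therefore applies to $\Delta^e(\tau)g_a(m\tau)$. It follows that $g_a(m\tau)$, and hence $g_a(\tau)$, is invariant under a congruence subgroup. The same is then true of $h$. \qed

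\end{document}
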